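\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Stability without Frustration Freeness]{Stability of Gapped Spin and Fermion Chains\\ without Frustration Freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spectral gap of a finite-range quantum spin chain is stable under weak perturbations if and only if its gapped ground state does not coexist with another phase of the same energy density. Neither frustration freeness nor local topological quantum order is assumed. All excitation energies of an open chain obey a Lipschitz bound in the perturbation, uniformly in the length. The perturbation need only have small surface energy, and this decay condition is optimal. We also prove stability for even fermion chains.
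\end{abstract}

\maketitle

\section{Introduction}

A gapped Hamiltonian represents a phase only if its gap survives weak extensive perturbations. Proofs of this property have relied on special features of the unperturbed model. They cover classical and on-site Hamiltonians \cite{KT,DFF,Ya,FP}, parent Hamiltonians of matrix product states \cite{Ya,SW,DFPR}, free fermions \cite{Ha19,DS}, and frustration free systems with local topological quantum order (LTQO) \cite{BHM,MZ,NSY1,NSY2}. For open chains, Moon and Nachtergaele \cite{MN} proved stability assuming frustration freeness, a gap on every interval, LTQO with a rate $n^{-\nu}$, $\nu>4$, and stretched exponential decay of the perturbation. Power-law perturbations of Ising and Kitaev chains were treated in \cite{LL}. The recent proof of the Haldane gap \cite{OAI} and its extensions \cite{Ta,Gr} reach frustrated models, by a finite-size test for translation invariant Hamiltonians with a self-adjoint spatial transfer operator.

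We show that in one dimension no such structure is needed. The only obstruction to stability is phase coexistence. In the translation invariant case, a gapped ground state is stable exactly when it is the only translation invariant ground state. The perturbations are only required to have small surface energy. The hypotheses of the spin chain theorem of \cite{MN} imply ours, with any rate in LTQO and without the exponential weight in the decay. Unlike those of \cite{MN}, our constants are not explicit.

The proof first uses the split property \cite{Ha07,Mat} to cut the chain into blocks. That gapped chains can be disentangled was shown, in a stronger form, by De Roeck, Fraas and Carvalho \cite{DFC}; see also \cite{KSY}. We need a version with an error that is small in energy, and we prove it directly. The main new step is to show that, in the absence of coexistence, every excited block costs a fixed energy. It ends with an averaging over windows in the manner of Knabe \cite{Kn}. We then block-diagonalize one interval at a time. This idea is due to Fr\"ohlich and Pizzo \cite{FP}, and was extended to coupled sites in \cite{DFPR}. Our version closes in the surface energy norm. As in \cite{BHM,MZ,MN}, the conclusion comes from a relative form bound.

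\section{Setting and Main Result}

\subsection{Notations}

Until Section \ref{sec:fermi}, every site of $\Z$ carries a copy of $\mathbb{C}^d$. We write $\A_X$ for the observables supported in $X$ and $\A$ for the quasi-local algebra. The letters $\La,I,J$ denote finite intervals. For a functional $\varphi$ on $\A$, $\norm{\varphi}_{x,r}$ is the norm of its restriction to $\A_{[x-r,x+r]}$.

An interaction $\Phi$ assigns a self-adjoint $\Phi(X)\in\A_X$ to each finite set $X$, and $\Phi_\La=\sum_{X\subset\La}\Phi(X)$. We measure perturbations by their surface energy,
\begin{equation}\label{eq:norm}
\norm{\Phi}=\sup_{x\in\Z}\ \sum_{X:\ \min X\le x\le\max X}\norm{\Phi(X)} .
\end{equation}
The norm used in \cite{MN} is $\norm{\Phi}_F=\sup_{x,y}F(|x-y|)^{-1}\sum_{X\ni x,y}\norm{\Phi(X)}$. One always has $\norm{\Phi}\le\norm{\Phi}_F\sum_{n\ge0}(n+1)F(n)$. If $\Phi$ is supported on intervals, as it is in \cite{MN}, then $\norm{\Phi}\le F(0)\norm{\Phi}_F$ for every $F$.

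For a self-adjoint matrix $A$, let $E_0(A)\le E_1(A)\le\cdots$ be the eigenvalues with multiplicity, and let $\la_j(A)=E_j(A)-E_0(A)$. A \emph{$D$-boundary term} for $\La$ is a self-adjoint $B\in\A_\La$ with $\norm{B}\le D$, supported on the sites within distance $D$ of the endpoints of $\La$. It may couple the two ends, so periodic boundary conditions are included.

\subsection{Assumptions}

The unperturbed interaction $\eta$ has range $R$ and satisfies $\norm{\eta(X)}\le M$. It need not be translation invariant or non-negative. Put $H_\La=\eta_\La$ and $h_x=\sum_{\min X=x}\eta(X)$, and for local $A$ write $[H,A]=\sum_x[h_x,A]$. We consider two conditions on a state $\om$ of $\A$.
\begin{enumerate}
\item[(G)] \textbf{Bulk gap}: there is $\gamma>0$ such that, for all local $A$,
\[
\om(A^*[H,A])\ge\gamma\big(\om(A^*A)-|\om(A)|^2\big).
\]
\item[(U)] \textbf{No coexistence}: for all $r\in\mathbb N$ and $\theta>0$ there is $\kappa=\kappa(r,\theta)$ such that, for all intervals $I$ and all states $\nu$,
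\[
\sum_{x\in I}\norm{\nu-\om}_{x,r}\le\theta|I|+\kappa\big(1+|\nu(H_I)-\om(H_I)|\big).
\]
\end{enumerate}
Condition (U) involves no rate. It says that states with the same energy density as $\om$ look like $\om$ near most sites. The ferromagnetic Ising chain satisfies (G) but not (U).

We use standard facts about ground states from \cite[Sections 5.3.3 and 6.2]{BR}. Under (G), $\om$ is a ground state and $0$ is a simple eigenvalue of its GNS Hamiltonian, so $\om$ is pure. Every ground state satisfies
\begin{equation}\label{eq:c0}
\om(H_I)\le E_0(H_I)+c_0,\qquad c_0=c_0(R,M).
\end{equation}
We also need the following consequence of the area law.

\begin{theorem}[Hastings \cite{Ha07}, Matsui \cite{Mat}]\label{thm:split}
If $\om$ satisfies \emph{(G)} for a bounded finite-range interaction, then $\om$ is split. That is, its GNS space factorizes as $\cH_-\otimes\cH_+$, with $\A_{(-\infty,0)}$ and $\A_{[0,\infty)}$ acting irreducibly on the two factors.
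\end{theorem}

\subsection{Uniqueness and local topological quantum order}

Suppose that $\eta\ge0$ is frustration free. Let $P_\La$ be the projection onto $\ker H_\La$, and let $\om_\La$ be the normalized trace on this kernel. The LTQO condition of \cite{MN} implies that, for some function $g$ decreasing to $0$,
\begin{equation}\label{eq:ltqo}
\norm{P_I(A-\om_\La(A))P_I}\le g(n-k)\norm{A}
\end{equation}
whenever $I=[x-n,x+n]\subset\La$, $k\le n$ and $A\in\A_{[x-k,x+k]}$.

\begin{proposition}\label{prop:criteria}
\emph{(i)} Let $\eta$ and $\om$ be translation invariant and assume \emph{(G)}. Then \emph{(U)} holds if and only if $\om$ is the only translation invariant ground state.

\emph{(ii)} Let $\eta\ge0$ be frustration free, with $H_I\ge\gamma(1-P_I)$ for $|I|>R$, and assume \eqref{eq:ltqo} with any $g$ decreasing to $0$. Then $\om=\lim_\La\om_\La$ exists and satisfies \emph{(G)} and \emph{(U)}.
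\end{proposition}

\begin{proof}
(i) The translation invariant ground states are the translation invariant minimizers of the energy density \cite{BR}. So (U) implies uniqueness. If (U) fails, there are $r$, $\theta$, intervals $I_n$ with $|I_n|\to\infty$, and states $\nu_n$ such that
\[
(\nu_n-\om)(H_{I_n})=o(|I_n|),\qquad \sum_{x\in I_n}\norm{\nu_n-\om}_{x,r}\ge\theta|I_n|.
\]
Consider the uniform measure on the translates of $\nu_n$ that bring a point of $I_n$ to the origin. Let $\mu$ be a limit point of these measures. Its barycenter is a translation invariant ground state, and $\int\norm{\nu-\om}_{0,r}\,d\mu(\nu)\ge\theta$. Since $\om$ is pure, the barycenter is not $\om$.

(ii) We have $\om_\La(P_I)=1$ for $I\subset\La$. So \eqref{eq:ltqo} shows that the limit exists, and that \eqref{eq:ltqo} holds with $\om$ in place of $\om_\La$. Next,
\[
\om_\La(A^*[H_\La,A])\ge\gamma\,\om_\La(A^*(1-P_\La)A)\longrightarrow\gamma\big(\om(A^*A)-|\om(A)|^2\big),
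\]
which is (G). With $p_x=\nu(1-P_{[x-n,x+n]})$ we have
\[
\norm{\nu-\om}_{x,r}\le g(n-r)+4\sqrt{p_x}\le g(n-r)+\theta/2+8p_x/\theta .
\]
Choose $n\ge R$ with $g(n-r)\le\theta/2$. The sum of $\gamma p_x$ over those $x$ with $[x-n,x+n]\subset I$ is at most $(2n+1)\nu(H_I)$, and $\om(H_I)=0$. This gives (U).
\end{proof}

\subsection{The main result}

\begin{theorem}[Stability for spin chains]\label{thm:main}
Assume \emph{(G)} and \emph{(U)}, and fix $D\ge0$. There is a constant $C$, depending only on $d,R,M,\gamma,D$ and the function $\kappa$, with the following property. Let $\La$ be an interval, $B$ a $D$-boundary term, and $\Phi$ an interaction on $\La$ with $\norm{\Phi}\le1/C$. Write $H^B=H_\La+B$. Then there are a unitary $U$ and a number $E$ such that
\begin{equation}\label{eq:form}
\pm\big(U^*(H^B+\Phi_\La)U-H^B-E\big)\le C\norm{\Phi}\big(1+H^B-E_0(H^B)\big).
\end{equation}
Moreover, for all $j$,
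\begin{equation}\label{eq:eig}
|\la_j(H^B+\Phi_\La)-\la_j(H^B)|\le C\norm{\Phi}\big(1+\la_j(H^B)\big).
\end{equation}
\end{theorem}

In particular, if $\la_{n-1}(H^B)\le T$ and $\la_n(H^B)-\la_{n-1}(H^B)\ge\gamma_0$, then the corresponding gap of $H^B+\Phi_\La$ is at least
\[
\gamma_0-C(2+2T+\gamma_0)\norm{\Phi}.
\]
Together with Proposition \ref{prop:criteria}(ii), this contains Theorem 3.11 and Proposition 3.12 of \cite{MN}, apart from the values of the constants. Hypothesis (U) cannot be weakened.

\begin{theorem}[Converse]\label{thm:converse}
Assume \emph{(G)}. If for every $D$ there is a $C$ such that \eqref{eq:eig} holds for all $\La$, $B$ and $\Phi$ as above, then \emph{(U)} holds.
\end{theorem}

Corollary \ref{cor:bulk} gives the stability of the gap of the infinite chain. Example \ref{ex:decay} shows that no weaker bound on the norms of terms supported on intervals suffices. Two-body couplings decaying as $|x-y|^{-s}$ are covered for $s>2$; we do not treat $1<s\le2$.

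For fermions we take one mode per site and an even interaction $\eta$. The state $\om$ is even, (G) is required for all local observables, and the norms in (U) are taken over even observables.

\begin{theorem}[Stability for fermion chains]\label{thm:fermi}
If a fermion chain satisfies \emph{(G)} and \emph{(U)}, then for every $D$ there is a $C$ such that \eqref{eq:eig} holds for all $\La$, all even $D$-boundary terms $B$ and all even $\Phi$ with $\norm{\Phi}\le1/C$.
\end{theorem}

\section{Stability of the spectral gap in spin chains}

\subsection{Cutting the chain}

This subsection uses only (G). We begin with an elementary rotation.

\begin{lemma}\label{lem:rot}
Let $G$ be self-adjoint, and let $\Om,\psi$ be unit vectors in its domain with $G\Om=0$ and $\ip{\Om,\psi}\ge0$. Put $Q=1-|\Om\rangle\langle\Om|$. There is a skew-adjoint $S$ of finite rank with
\[
e^S\Om=\psi,\qquad\norm{S}\le2\norm{Q\psi},\qquad\norm{e^{\pm S}Ge^{\mp S}-G}\le\norm{[G,S]}\le2\norm{G\psi}.
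\]
\end{lemma}

\begin{proof}
Let $\ip{\Om,\psi}=\cos t$ with $t\in[0,\pi/2]$, and take $S=\frac{t}{\sin t}\big(|Q\psi\rangle\langle\Om|-|\Om\rangle\langle Q\psi|\big)$. Then $[G,S]=\frac{t}{\sin t}\big(|G\psi\rangle\langle\Om|+|\Om\rangle\langle G\psi|\big)$, and $G\psi\perp\Om$.
\end{proof}

Fix $a\in\Z$, and let $\chi_a$ be the sum of the $\eta(X)$ with $\min X<a\le\max X$. For a local unitary $u$, put
\[
\om^u=\om(u\,\cdot\,u^*),\qquad y=\chi_a+u^*[H,u].
\]
Thus $y$ is local, and formally $u^*Hu=H_{<a}+H_{\ge a}+y$. Let $\E_-$ and $\E_+$ be the partial expectations over $(-\infty,a)$ and $[a,\infty)$ in the corresponding restrictions of $\om^u$. Decompose $y=y^-+y^++w$, where
\[
y^-=\E_+y,\qquad y^+=\E_-(1-\E_+)y,\qquad w=(1-\E_-)(1-\E_+)y .
\]
Then $y^-$ and $y^+$ act to the left and to the right of the cut, and $\E_\pm w=0$. All three terms have norm at most $4\norm{y}$.

\begin{lemma}\label{lem:cut}
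There is a constant $M_1=M_1(R,M)$ with the following property. For every $\delta>0$ there is $r>R$, depending only on $\delta,d,R,M,\gamma$, such that every $a\in\Z$ admits a unitary $u_a$ supported in $[a-r+R,a+r-R)$ whose associated operators satisfy
\[
\norm{y_a}<M_1,\qquad\om^{u_a}(w_a^2)<\delta^2 .
\]
\end{lemma}

It is essential that $M_1$ does not depend on $\delta$.

\begin{proof}
First let $a=0$, and ignore the size of the support. Work in the GNS representation, with cyclic vector $\Om$ and Hamiltonian $H$. The operator $H-\chi_0$ implements the decoupled dynamics, which preserves the bounded operators on each of the factors in Theorem \ref{thm:split}. Hence $H-\chi_0=H_-\otimes1+1\otimes H_+$ with self-adjoint $H_\pm$. Its spectrum is the closure of the sum of the spectra of $H_\pm$, and it meets $[-\norm{\chi_0},\norm{\chi_0}]$. So there are unit vectors $f_\pm$, in bounded spectral subspaces of $H_\pm$, such that $\Xi=f_-\otimes f_+$ satisfies $\norm{H\Xi}\le2\norm{\chi_0}+1$. Adjust the phase of $\Xi$, and take $S$ from Lemma \ref{lem:rot} with $e^S\Om=\Xi$.

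We approximate $S$ and $[H,S]$ simultaneously. The operator $S'=S-i[H,S]$ is skew-adjoint, with norm bounded in terms of $R$ and $M$. By the Kaplansky density theorem there are skew-adjoint $A_n\in\A$ with $\norm{A_n}\le\norm{S'}$ and $A_n\to S'$ strongly. Put
\[
S_n=\int_0^\infty e^{-t}\,e^{itH}A_ne^{-itH}\,dt\in\A .
\]
The same integral applied to $S'$ gives $S$. Therefore $S_n\to S$ and $i[H,S_n]=S_n-A_n\to i[H,S]$ strongly, with norms at most $2\norm{S'}$. The local observables form a core for the generator of the dynamics. So we may take $S_n$ local, at the price of adding $1$ to these bounds.

Let $u_n=e^{-S_n}$, and let $y_n,w_n$ be the associated operators. Then $u_n^*\Om\to\Xi$, and
\[
y_n=\chi_0+\int_0^1e^{tS_n}[S_n,H]e^{-tS_n}\,dt\longrightarrow y:=\chi_0+e^SHe^{-S}-H
\]
strongly. Also $\norm{y_n}<M_1:=\norm{\chi_0}+2\norm{S'}+2$, where we replace the right side by its upper bound in terms of $R$ and $M$. The states $\om^{u_n}$ converge in norm to the state of $\Xi$. Up to an error vanishing in norm, we may therefore compute $w_n$ with partial expectations in $f_\pm$. It follows that
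\[
w_nu_n^*\Om\longrightarrow\big(1-|f_-\rangle\langle f_-|\big)\otimes\big(1-|f_+\rangle\langle f_+|\big)\,y\,\Xi .
\]
Since $e^SHe^{-S}\Xi=0$, we have $y\Xi=-H_-f_-\otimes f_+-f_-\otimes H_+f_+$. The limit is thus zero, and $u_n$ satisfies both inequalities for large $n$.

Finally, consider all pairs $(\eta,\om)$ that satisfy (G) with the given $d,R,M,\gamma$. They form a translation invariant set, which is compact for termwise convergence of $\eta$ and weak$^*$ convergence of $\om$. For a fixed local $u$, the two strict inequalities define an open subset. We have shown that these subsets form a cover. A finite subcover gives $r$.
\end{proof}

For $a'-a\ge2r$ put $u=u_au_{a'}$ and
\[
H'_{aa'}=H_{[a,a')}+y_a^++y_{a'}^- .
\]
In $u^*Hu$, the interval $[a,a')$ has Hamiltonian $H'_{aa'}$ and is coupled to the rest only by $w_a+w_{a'}$.

\begin{lemma}\label{lem:block}
For every projection $Q\in\A_{[a,a')}$,
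\begin{equation}\label{eq:block}
H'_{aa'}-\om^u(H'_{aa'})\ge\gamma Q-2\delta-3\gamma\,\om^u(Q)^{1/2}.
\end{equation}
If $1-Q$ projects onto a ground state vector of $H'_{aa'}$, then $\om^u(Q)\le2\delta/\gamma$. Consequently $\la_1(H'_{aa'})\ge\gamma-2\delta-3\sqrt{2\gamma\delta}$.
\end{lemma}

\begin{proof}
Let $\rho$ be the density matrix of $\om^u$ on $[a,a')$. Take a unit vector $\xi$ and an orthonormal basis $(e_k)$ on this interval, and put $A_k=|\xi\rangle\langle e_k|$. The state $\sigma=\sum_k\om^u(A_k^*\cdot A_k)$ is the product of $\xi$ with the restriction of $\om^u$ to the complement. Summing (G) over the operators $uA_ku^*$ gives
\[
(\sigma-\om^u)(H'_{aa'}+w_a+w_{a'})\ge\gamma\big(1-\norm{\rho\xi}^2\big).
\]
The operators $w_a$ and $w_{a'}$ have expectation zero in $\sigma$, because $\E_\pm w=0$. In $\om^u$ their expectations have modulus at most $\delta$. Hence
\[
\ip{\xi,H'_{aa'}\xi}-\om^u(H'_{aa'})\ge\gamma\big(1-\norm{\rho\xi}^2\big)-2\delta .
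\]
Since $\norm{\rho\xi}\le\norm{(1-Q)\xi}+\om^u(Q)^{1/2}$, we obtain \eqref{eq:block}. If $\xi$ is a ground state vector, the left side is non-positive, so $\ip{\xi,\rho\xi}\ge\norm{\rho\xi}^2\ge1-2\delta/\gamma$. The bound on $\la_1$ follows from \eqref{eq:block} on the range of this $Q$.
\end{proof}

\subsection{The energy cost of excited blocks}

Consider a chain of finite-dimensional Hilbert spaces, called blocks, each with a unit vector $\Om_i$. We write $\Om$ for the product of these vectors over any interval $I$, and we put
\[
Q_I=1-|\Om\rangle\langle\Om|\ \text{ on }I,\qquad N_I=\sum_{i\in I}Q_i\ge Q_I .
\]
We will repeatedly use that a self-adjoint $Y$ supported in $I$ satisfies
\begin{equation}\label{eq:offdiag}
\norm{Y-Q_IYQ_I}\le2\norm{Y\Om}.
\end{equation}
A \emph{reference Hamiltonian} with constants $(c,M_2)$ is a sum $K=\sum_iG_i+\sum_ik_i$ of self-adjoint terms that annihilate $\Om$, where $G_i$ acts on block $i$ and $k_i$ on blocks $i,i+1$, such that
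\[
\norm{k_i}\le M_2,\qquad K_I\ge cN_I\quad\text{for every interval }I.
\]
Here $K_I$ is the sum of the terms inside $I$. No bound on $\norm{G_i}$ is required.

Given $\delta$ and $\ell\ge2r$, take the blocks $\La_i=[i\ell,(i+1)\ell)$. Let $\Om_i$ be a ground state vector of $H'_{i\ell,(i+1)\ell}$, and let $G_i\ge0$ be this operator minus its lowest eigenvalue. Put
\[
k_i=Q_{\{i,i+1\}}\,w_{(i+1)\ell}\,Q_{\{i,i+1\}},\qquad M_2=4M_1 .
\]

\begin{proposition}\label{prop:peierls}
Assume \emph{(G)} and \emph{(U)}. For every $\ep>0$ one can choose $\delta$ and $\ell$ such that $\norm{w_{(i+1)\ell}-k_i}\le\ep$ for all $i$, and $K$ is a reference Hamiltonian with constants $(\gamma/7,M_2)$.
\end{proposition}

\begin{proof}
Fix an integer $m\ge84M_2/\gamma$. We write $o(1)$ for quantities that vanish as $\delta\to0$, uniformly in $\ell$ and in all positions. Let $\alpha(A)=UAU^*$ be the automorphism defined by the formal product $U=\prod_iu_{i\ell}$, and put $\om'=\om\circ\alpha$. Lemma \ref{lem:block} gives $\om'(Q_i)\le2\delta/\gamma$. So on two adjacent blocks, $\om'$ is $o(1)$-close in norm to $\Om$. Since $\om'(w_{i\ell}^2)\le\delta^2$ and $\norm{w_{i\ell}}\le M_2$, we get $\norm{w_{i\ell}\Om}=o(1)$. By \eqref{eq:offdiag}, $\norm{w_{(i+1)\ell}-k_i}=o(1)$.

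\emph{Short windows.} Let $\Delta=[p,p']$ consist of at most $m$ blocks, and let $\xi$ be a unit vector on $\Delta$. Define a state $\sigma$ by requiring $\sigma\circ\alpha$ to be the product of $\xi$ with the restriction of $\om'$ to the other blocks. Then $(\sigma-\om)(h_x)=0$ unless $(p-1)\ell\le x<(p'+2)\ell$. Put $\cE=\sum_x(\sigma-\om)(h_x)$. As in the proof of Lemma \ref{lem:block}, $\cE$ is a sum of terms $\om(A^*[H,A])$, so $\cE\ge0$. Moreover
\[
\cE=(\sigma\circ\alpha-\om')\Big(\sum_{i=p}^{p'}G_i+\sum_{i=p}^{p'+1}w_{i\ell}\Big).
\]
The two outer couplings have expectation zero in $\sigma\circ\alpha$. Also $\om'(G_i)\ge0$ and $|\om'(w_{i\ell})|\le\delta$. Therefore
\begin{equation}\label{eq:upper}
\cE\le\ip{\xi,K_\Delta\xi}+o(1).
\end{equation}

To bound $\cE$ from below, we cut the chain at all other positions and average. For $a'-a\ge2r$ and $u=u_au_{a'}$,
\[
uH'_{aa'}u^*=\sum_{a\le x<a'}h_x+z_a^++z_{a'}^-,
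\]
where
\[
z_a^+=u_a[H_{\ge a},u_a^*]+u_ay_a^+u_a^*,\qquad z_a^-=u_a[H_{<a},u_a^*]+u_ay_a^-u_a^*-\chi_a .
\]
The operators $z_a^\pm$ are supported in $[a-r,a+r]$. Their norms are bounded by a constant $M_\delta$ that does not depend on $\ell$.

Let $a\in\La_{i-2}$ and $a'=a+4\ell$. The projection $\alpha(Q_i)$ is supported in $[a+r,a'-r)$, so it commutes with $u$. Its expectation in $\om$ is at most $2\delta/\gamma$. Conjugating \eqref{eq:block} by $u$ gives
\begin{equation}\label{eq:shifted}
(\sigma-\om)\Big(\sum_{a\le x<a+4\ell}h_x+z_a^++z_{a+4\ell}^-\Big)\ge\gamma\,\sigma(\alpha(Q_i))-o(1).
\end{equation}
Sum this over $(p-5)\ell\le a<(p'+2)\ell$. Each $h_x$ that contributes to $\cE$ occurs $4\ell$ times, and each $i\in\Delta$ occurs $\ell$ times. With $I=[(p-5)\ell,(p'+6)\ell)$ we obtain
\[
4\ell\,\cE+2M_\delta\sum_{x\in I}\norm{\sigma-\om}_{x,r}\ge\ell\big(\gamma\ip{\xi,N_\Delta\xi}-o(1)\big).
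\]
Now apply (U) with $\theta=\delta/M_\delta$, and choose $\ell\ge2M_\delta\,\kappa(r,\theta)/\delta$. Since $(\sigma-\om)(H_I)=\cE$, the second term on the left is at most $2\delta(m+10)\ell+\delta\ell(1+\cE)$. For $\delta\le1$ this yields $5\cE\ge\gamma\ip{\xi,N_\Delta\xi}-o(1)$. Together with \eqref{eq:upper},
\[
K_\Delta\ge\tfrac{\gamma}{5}N_\Delta-o(1).
\]
Both operators annihilate $\Om$, and $N_\Delta\ge1$ on its orthogonal complement. So for small $\delta$ we have $K_\Delta\ge\frac\gamma6N_\Delta$.

\emph{Arbitrary intervals.} Let $I$ now be any interval of blocks. Sum the last inequality over the nonempty windows $\Delta=I\cap[j,j+m)$. Each block occurs $m$ times and each bond $m-1$ times. Since $k_i\ge-M_2(Q_i+Q_{i+1})$,
\[
mK_I\ge\frac{m\gamma}{6}N_I+\sum_{\{i,i+1\}\subset I}k_i\ge\Big(\frac{m\gamma}6-2M_2\Big)N_I\ge\frac{m\gamma}{7}N_I .\qedhere
\]
\end{proof}

\subsection{Block diagonalization}

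We now work on a finite chain of blocks $[1,n]$, and write $N=N_{[1,n]}$. For a family $Y=(Y_I)$ of operators supported on intervals, we use the same letter for its sum and set
\[
\norm{Y}_q=\max_i\sum_{I\ni i}|I|^q\norm{Y_I}.
\]
A self-adjoint family is \emph{diagonal} if $Y_I\Om=0$ for all $I$. In that case
\begin{equation}\label{eq:diag}
\pm Y\le\sum_I\norm{Y_I}Q_I\le\norm{Y}_0\,N .
\end{equation}
A \emph{circuit} is an ordered product $U=U_1U_2\cdots$ of finitely many unitaries, with $U_t$ supported on an interval $I_t$. Its size is measured by
\[
[U]_q=\max_i\sum_{t:\ I_t\ni i}|I_t|^q\norm{U_t-1}.
\]

\begin{proposition}\label{prop:diag}
Let $K$ be a reference Hamiltonian with constants $(c,M_2)$, and let $q\in\{0,2\}$. There are $\ep_0\in(0,c/2]$ and $C_0$, depending only on $c$ and $M_2$, such that the following holds. Let $W^0$ be diagonal with $\norm{W^0}_{q+1}\le\ep_0$, and let $V$ be a self-adjoint family with $\norm{V}_q\le\ep_0$. Then there are a circuit $U$, a diagonal family $W$ and a number $E$ with
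\[
U^*(K+W^0+V)U=K+W^0+W+E,\qquad\norm{W}_q+[U]_q\le C_0\norm{V}_q .
\]
\end{proposition}

\begin{proof}
An integer $m\ge1$ will be fixed below. Let $\tilde I$ and $I^*$ be the enlargements of $I$ by $m$ and by $m+1$ blocks on each side, within $[1,n]$. Constants $C$ depend only on $c$ and $M_2$, while constants $C_m$ may also depend on $m$.

We process the intervals one at a time, in order of nondecreasing length. At every stage the conjugated Hamiltonian has the form
\[
K+W^0+E+\sum_{J\text{ processed}}W_{(J)}+\sum_{J\text{ unprocessed}}V_J ,
\]
where $W_{(J)}$ is supported in $J^*$ and annihilates $\Om$. Each step adds \emph{increments} to some of the unprocessed $V_J$. Let $v_J$ be the initial norm of $V_J$ plus the norms of all increments it has received so far, and put $a=\max_i\sum_{J\ni i}|J|^qv_J$. We prove inductively that
\begin{equation}\label{eq:ind}
\norm{V_J}\le v_J,\qquad\norm{W_{(J)}}\le Cv_J,\qquad a\le2\norm{V}_q,
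\end{equation}
where $\norm{V}_q$ refers to the initial family.

\emph{The rotation.} Let $I$ be the next interval, and put $v=\norm{V_I}$. Let $G$ be the sum of $K_{\tilde I}$, the terms $W^0_J$ with $J\subset I$, and the terms $W_{(J)}$ with $J^*\subset I$. Then $G\Om=0$. If $\ep_0$ is small in terms of $m$, then \eqref{eq:diag} and \eqref{eq:ind} give $G\ge\frac c2N_{\tilde I}$ and $v\le c/8$.

Let $\psi$ be a ground state vector of $G+V_I$ on $\tilde I$, with energy $e$ and $\ip{\Om,\psi}\ge0$. Then $|e|\le v$, $\norm{G\psi}\le2v$ and $\norm{Q_{\tilde I}\psi}\le4v/c$. Lemma \ref{lem:rot} gives a unitary $U_I$ on $\tilde I$ with $U_I\Om=\psi$ and $\norm{U_I-1}\le Cv$, such that
\[
U_I^*(G+V_I)U_I=G+e+X_0,\qquad X_0\Om=0,\qquad\norm{X_0}\le Cv .
\]
We conjugate the whole Hamiltonian by $U_I$.

\emph{Decay in the margin.} Let $p=\max I$, and suppose $p+m<n$. For $p\le j\le p+m$ put $T_j=Q_{[j,p+m]}$. If $j>p$, then $T_j$ commutes with every term of $G+V_I$ except $k_{j-1}$. Also $k_{j-1}(1-T_j)=k_{j-1}(T_{j-1}-T_j)$, because $k_{j-1}\Om=0$. Pairing $(G+V_I-e)\psi=0$ with $T_j\psi$ gives
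\[
\frac c4\norm{T_j\psi}^2\le\ip{T_j\psi,(G+V_I-e)T_j\psi}\le M_2\norm{T_j\psi}\,\norm{(T_{j-1}-T_j)\psi}.
\]
Since $\norm{(T_{j-1}-T_j)\psi}^2=\norm{T_{j-1}\psi}^2-\norm{T_j\psi}^2$, we get $\norm{T_j\psi}\le\zeta\norm{T_{j-1}\psi}$ for some $\zeta=\zeta(c,M_2)<1$. Hence $\norm{Q_{p+m}\psi}\le C\zeta^mv$. The same argument applies on the left.

\emph{The other terms.} There are three kinds.

(a) At most two couplings $k$ of $K$ cross the boundary of $\tilde I$. For each of them, $X=U_I^*kU_I-k$ satisfies $\norm{X}\le Cv$. By the margin estimate, $\norm{X\Om}=\norm{k(\psi\otimes\Om)}\le C\zeta^mv$. We define $W_{(I)}$ as $X_0$ plus the operators $Q_{I^*}XQ_{I^*}$. The remainders $X-Q_{I^*}XQ_{I^*}$ are increments to $V_{I^*}$. By \eqref{eq:offdiag} they have norm at most $C\zeta^mv$.

(b) An unprocessed $V_J$ with $J\ne I$ and $J\supset\tilde I$ is replaced by $U_I^*V_JU_I$. This changes neither its support nor its norm.

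(c) Let $Y$ be any remaining term $V_J$, $W_{(J)}$ or $W^0_J$ whose supporting interval meets $\tilde I$. We keep $Y$, and add the increment $U_I^*YU_I-Y$ to $V_{I^*\cup J^*}$. Its norm is at most $Cv\norm{Y}$.

If $I\ne[1,n]$, all increments go to intervals longer than $I$, and these are unprocessed. If $I=[1,n]$, there are no increments. It remains to verify the last bound in \eqref{eq:ind}.

\emph{Summing the increments.} We bound the contribution to $a$ of all increments up to and including the present step. In these bounds $v_J$ and $a$ have their values before the present step. Note that $|I^*\cup J^*|\le C_m|I||J|$.

The increments in (a) contribute at most $C\zeta^m(2m+3)^3a$. We fix $m$ so that this is at most $a/4$.

In (c), the supporting interval of $Y$ meets $\tilde I$ and is not contained in $I$. It therefore contains a block of $\tilde I\setminus I$, and so an endpoint of $I$ lies within distance $2m+1$ of $J$. For $Y=V_J$ and $Y=W_{(J)}$, it is also true that an endpoint of $J$ lies within distance $2m+1$ of $I$. In the first case this holds because $J\not\supset\tilde I$, and in the second because $|J|\le|I|$. Write $I\sim J$ when both endpoint conditions hold. This relation is symmetric. For fixed $I$, every $J\sim I$ contains one of at most $C_m$ given blocks. So these increments contribute, at a block $i$, at most
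\[
C_m\sum_{I:\ I^*\ni i}|I|^qv_I\sum_{J\sim I}|J|^qv_J\le C_ma^2 .
\]

For $Y=W^0_J$, the pairs with $i\in I^*$ contribute at most $C_ma\norm{W^0}_q$ in the same way. For the pairs with $i\in J^*$, we use
\[
\sum_{I:\ \tilde I\cap J\ne\emptyset}|I|^qv_I\le(|J|+2m)\,a
\]
and obtain at most $C_ma\norm{W^0}_{q+1}$.

The new value of $a$ is thus at most
\[
\norm{V}_q+\tfrac14a+C_m(a+\ep_0)a\le2\norm{V}_q ,
\]
provided $\ep_0$ is small. This closes the induction. After the last step no $V_J$ remains. The stated bounds follow from $\norm{W_{(I)}}+\norm{U_I-1}\le Cv_I$.
\end{proof}

The next lemma transports other operators through such a circuit.

\begin{lemma}\label{lem:transport}
Let $q\in\{0,1\}$ and $[U]_{q+1}\le1/12$. For every family $Y$ there is a family $Y'$ with sum $U^*YU$ and $\norm{Y'}_q\le2\norm{Y}_q$. Every interval that carries a term of $Y'$ contains one that carries a term of $Y$.
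\end{lemma}

\begin{proof}
Conjugate by the $U_t$ in order. If $J\supset I_t$, conjugate $Y_J$ in place. If $J$ meets $I_t$ without containing it, add $U_t^*Y_JU_t-Y_J$ to the term on $I_t\cup J$. In this case $I_t$ contains an endpoint of $J$, and $|I_t\cup J|\le|I_t||J|$. Define $a$ as in the previous proof. At a block $i$, the increments with $i\in J$ contribute at most $4[U]_q\,a$. Those with $i\in I_t$ contribute at most $2[U]_{q+1}\,a$. So the new value of $a$ is at most $\norm{Y}_q+a/2$, and $a\le2\norm{Y}_q$ throughout.
\end{proof}

\subsection{The relative form bound}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $c=\gamma/7$. Take $\ep_0$ and $C_0\ge1$ from Proposition \ref{prop:diag}, valid for both values of $q$. Apply Proposition \ref{prop:peierls} with $\ep$ so small that $8C_0\ep\le\min\{\ep_0,1/12\}$. This fixes $\delta$, $r$ and $\ell$. From now on $C$ denotes constants with the dependence stated in the theorem.

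Keep the blocks $\La_i$ whose distance from $\Z\setminus\La$ exceeds $\ell+D$. If there are fewer than two of them, then $|\La|\le C$ and \eqref{eq:form} holds with $U=1$. Otherwise, regard the two leftover pieces of $\La$ as a first and a last block. On these two, choose $\Om_i$ arbitrarily, put $G_i=cQ_i$, and let the adjacent couplings $k_i$ vanish. We still have a reference Hamiltonian $K$.

Let $U_F$ be the product of the $u_{i\ell}$ at all cuts between these blocks. Up to a constant,
\[
U_F^*H^BU_F=K+V^0+B'.
\]
Here $V^0$ consists of the terms $w_{(i+1)\ell}-k_i$ between kept blocks, so $\norm{V^0}_2\le8\ep$. The operator $B'$ is supported on the first two and the last two blocks, and $\norm{B'}\le C$.

Apply Proposition \ref{prop:diag} with $q=2$, perturbation $V^0$, and no diagonal term. It gives a circuit $U_0$ with $[U_0]_2\le1/12$ and a diagonal $W^0$ with $\norm{W^0}_2\le\ep_0$. Up to a constant, $U_FU_0$ transforms $H^B$ into
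\[
\hat H=K+W^0+B'',\qquad B''=U_0^*B'U_0 .
\]
By \eqref{eq:diag}, $K+W^0\ge\frac c2N$. Also $E_0(\hat H)\le\ip{\Om,\hat H\Om}\le\norm{B'}$. Therefore
\begin{equation}\label{eq:Nbound}
N\le C\big(1+\hat H-E_0(\hat H)\big).
\end{equation}

The operator $U_F^*\Phi(X)U_F$ is supported within distance $2r$ of $[\min X,\max X]$. So $U_F^*\Phi_\La U_F$ is the sum of a family with $\norm{\cdot}_0\le C\norm{\Phi}$. By Lemma \ref{lem:transport}, $U_FU_0$ transforms $\Phi_\La$ into a self-adjoint family $V$ with $\norm{V}_0\le C\norm{\Phi}$. For small $\norm{\Phi}$ we may apply Proposition \ref{prop:diag} again, now with $q=0$ and the diagonal term $W^0$. This gives
\[
U_1^*(\hat H+V)U_1=\hat H+W+E+(U_1^*B''U_1-B''),\qquad\norm{W}_0+[U_1]_0\le C\norm{\Phi}.
\]

It remains to bound the last term. The blocks have bounded dimension. So $B'$ is a sum of at most $C$ products $AA'$ of operators of norm at most $C$, with $A$ on the first two blocks and $A'$ on the last two. Lemma \ref{lem:transport} with $q=1$ gives $U_0^*AU_0=\sum_{J\ni1}A_J$ with $\sum_J|J|\norm{A_J}\le4\norm{A}$. Since $\norm{[U_1,A_J]}\le2|J|\,[U_1]_0\norm{A_J}$, we obtain $\norm{[U_1,U_0^*AU_0]}\le C\norm{\Phi}$. The same holds for $A'$. Hence $\norm{U_1^*B''U_1-B''}\le C\norm{\Phi}$.

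Combining this with \eqref{eq:diag} and \eqref{eq:Nbound} proves \eqref{eq:form}, with $U=(U_FU_0)U_1(U_FU_0)^*$. The min-max principle then gives
\[
|E_j(H^B+\Phi_\La)-E_j(H^B)-E|\le C\norm{\Phi}\big(1+\la_j(H^B)\big).
\]
Subtracting the case $j=0$ and doubling $C$ gives \eqref{eq:eig}.
\end{proof}

\subsection{Necessity and the thermodynamic limit}

A stable gap above any group of low-lying states forces (U).

\begin{proposition}\label{prop:nec}
Let $\om$ be a ground state of $\eta$. Suppose there are constants $D,T,\gamma_0>0$ and, for all long intervals $\La$, $D$-boundary terms $B_\La$ and integers $n=n_\La\ge1$, such that the eigenvalues of $H_\La+B_\La+\Phi_\La$ satisfy
\[
\la_{n-1}\le T,\qquad\la_n-\la_{n-1}\ge\gamma_0
\]
whenever $\norm{\Phi}$ is below a positive threshold depending only on the range of $\Phi$. Then \emph{(U)} holds.
\end{proposition}

\begin{proof}
Fix $r$. Let $Z=\sum_xz_x$, where the $z_x\in\A_{[x-r,x+r]}$ are self-adjoint contractions and $[x-r,x+r]\subset\La$. For small $|t|$ put $H(t)=H_\La+B_\La+tZ$. Let $P_t$ project onto its $n$ lowest levels, and let $\mu_t$ be the normalized trace on the range of $P_t$.

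By \cite{BMNS}, $\dot P_t=i[D_t,P_t]$ with $D_t=\int f(s)\,e^{isH(t)}Ze^{-isH(t)}\,ds$. Here $f$ is bounded, depends only on $\gamma_0$, and decays faster than any power. The Lieb--Robinson bound, with $\La$ regarded as a ring, gives $\norm{[D_t,z_x]}\le C$. The constant $C$ does not depend on $\La$ or on the choice of the $z_x$. Hence $|\frac{d}{dt}\mu_t(Z)|\le C|\La|$. Also $\frac d{dt}\mu_t(H(t))=\mu_t(Z)$. So every state $\nu$ satisfies
\[
\nu(H(t))\ge\mu_t(H(t))-T\ge E_0(H(0))+t\mu_0(Z)-Ct^2|\La|-T .
\]
Using both signs of $t$, we get for small $t>0$
\[
t\,|\nu(Z)-\mu_0(Z)|\le\nu(H(0))-E_0(H(0))+Ct^2|\La|+T .
\]
Add this inequality for $\nu$ and for $\om$, and use \eqref{eq:c0}. The result is
\[
|(\nu-\om)(Z)|\le2Ct|\La|+t^{-1}\big(|(\nu-\om)(H_\La)|+C'\big).
\]
Maximizing over the $z_x$ and taking $t$ small gives (U). Short intervals and the $2r$ omitted sites only affect $\kappa$.
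\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
For $\La=[a,a')$ take $B_\La=y_a^++y_{a'}^-$, with $\delta$ fixed and small. By Lemma \ref{lem:block}, $\la_1(H_\La+B_\La)\ge\gamma/2$. By \eqref{eq:eig}, Proposition \ref{prop:nec} applies with $n=1$.
\end{proof}

\begin{corollary}\label{cor:bulk}
Assume \emph{(G)} and \emph{(U)}, and let $0<\gamma'<\gamma$. There is $\ep>0$ such that, for every interaction $\Phi$ on $\Z$ with $\norm{\Phi}\le\ep$, the interaction $\eta+\Phi$ has a ground state satisfying \emph{(G)} with gap $\gamma'$. If $\Phi$ has finite range, this state also satisfies \emph{(U)}. In particular, the finite-range interactions that admit a state with \emph{(G)} and \emph{(U)} form an open set for the norm \eqref{eq:norm}.
\end{corollary}

\begin{proof}
Take $B_\La$ as in the previous proof, with $\delta$ so small that the gap in Lemma \ref{lem:block} exceeds $\gamma'$. By Theorem \ref{thm:main} there is $\ep$ such that $\la_1(H_\La+B_\La+\Phi_\La)\ge\gamma'$ for all long $\La$ whenever $\norm{\Phi}\le2\ep$. For local $A$, the commutators with these Hamiltonians converge in norm as $\La\uparrow\Z$. So every weak$^*$ limit of their ground states satisfies (G) with gap $\gamma'$. If $\Phi$ has finite range and $\norm{\Phi}\le\ep$, Proposition \ref{prop:nec} applies to $\eta+\Phi$.
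\end{proof}

\section{Stability of the spectral gap in fermion chains}\label{sec:fermi}

As in \cite{MN}, we use the Jordan--Wigner transformation. We first fold the chain, so that all strings are finite and a pure fermion state gives a pure spin state.

\subsection{Folding}

Assign the modes $x$ and $-1-x$ to the site $x\ge0$. We call the non-negative and the negative modes the two \emph{legs}. The Jordan--Wigner transformation for the order $0,-1,1,-2,\dots$ is an isomorphism from the CAR algebra onto the algebra of a spin chain on $[0,\infty)$ with $d=4$. It maps local observables onto local observables. An even observable on $X$ is mapped into the smallest interval containing the folded image of $X$. Thus $\eta$ becomes a bounded interaction of range $R$, and the norm \eqref{eq:norm} of an even perturbation at most doubles.

On the sites $x<0$ add independent spins with Hamiltonian $\gamma\sum_xQ_x$, in their product ground state. The resulting state $\hat\om$ of the full spin chain satisfies (G) with the same $\gamma$.

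\begin{lemma}\label{lem:fold}
The state $\hat\om$ satisfies \emph{(U)}, with a function $\hat\kappa$ that depends only on $R,M,\gamma$ and $\kappa$.
\end{lemma}

\begin{proof}
Write $\norm{\cdot}^+_{x,L}$ for the norm on the even fermion observables of $[x-L,x+L]$. We claim that for all $r$ and $\theta$ there are $L$ and $\theta'>0$, depending otherwise only on $R,M,\gamma$, such that for all $x\ge L$ and all states $\nu$,
\begin{equation}\label{eq:fold}
\norm{\nu-\hat\om}_{x,r}\le\theta+\frac{2}{\theta'}\Big(\norm{\nu-\om}^+_{x,L}+\norm{\nu-\om}^+_{-1-x,L}\Big).
\end{equation}

If not, take counterexamples with $L\to\infty$ and $\theta'\to0$. Translate $x$ to the origin and pass to a convergent subsequence. We obtain a spin chain on $\Z$ with two distinct states $\om_\infty$ and $\nu_\infty$. They agree on the commuting algebras $\mathfrak B_1$ and $\mathfrak B_2$ of even observables of the two legs. The limiting interaction is a sum of two parts, with values in $\mathfrak B_1$ and in $\mathfrak B_2$. The state $\om_\infty$ satisfies (G), and so does its restriction to each $\mathfrak B_k$. All three states are therefore pure. A state with a pure marginal is a product. So $\nu_\infty=\om_\infty$ on the algebra generated by $\mathfrak B_1$ and $\mathfrak B_2$. This is the fixed point algebra of the group generated by the parities of the two legs.

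The state $\om_\infty$ is invariant under this group. Indeed it is even, and it remains to see that $\om_\infty(A_2A_1)=0$ when $A_k$ is odd and local on leg $k$. Take the same limit for the fermion system. This gives two decoupled legs in an even state that satisfies (G) and agrees with $\om_\infty$ on even observables. For its dynamics $\tau_t$ we have
\[
\om_\infty(A_2\tau_t(A_1))=-\om_\infty(\tau_t(A_1)A_2).
\]
The left side has frequencies in $[\gamma,\infty)$ and the right side in $(-\infty,-\gamma]$, so both vanish.

Thus $\om_\infty$ is the average of $\nu_\infty$ over the group. By purity $\nu_\infty=\om_\infty$. This contradiction proves \eqref{eq:fold}.

For $x<-r$ we have instead
\[
\norm{\nu-\hat\om}_{x,r}\le\theta+\theta^{-1}\sum_{|x'-x|\le r}\nu(Q_{x'}).
\]
Sum these bounds over $x\in I$, and apply the fermionic condition (U) to each leg, with parameters $L$ and $\theta\theta'$. This introduces the excess energies of the two legs and of the independent spins in $I$. By \eqref{eq:c0}, each of the three is bounded below by a constant. Up to a constant, their sum is the excess energy of the spin chain in $I$. Hence each is bounded in modulus by a constant plus the modulus of the total. This proves (U), with $5\theta$ in place of $\theta$.
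\end{proof}

\subsection{Reduction to spin chains}

\begin{proof}[Proof of Theorem \ref{thm:fermi}]
If $|\La|$ is odd, add one site and cancel its couplings by changing $B$. This only doubles all multiplicities and increases $D$ by a constant. The hypotheses keep their constants under translations, so we may assume that $\La=[-n,n-1]$. Folding maps $H_\La+B+\Phi_\La$ to a spin Hamiltonian on $[0,n-1]$ with the same spectrum. It maps $B$ to a boundary term at the right end. Now apply Theorem \ref{thm:main}. By Lemma \ref{lem:fold}, its constant does not depend on where the chain was folded.
\end{proof}

The $\Z_2$-LTQO condition of \cite{MN} is \eqref{eq:ltqo} for even $A$ only. The proof of Proposition \ref{prop:criteria}(ii) then gives (U), and (G) for even observables. If \eqref{eq:ltqo} also holds for odd $A$, we get all of (G). In general, the gap for odd observables is an additional hypothesis, which excludes an unpaired Majorana mode in the bulk. In this one respect Theorem \ref{thm:fermi} does not contain the fermion theorem of \cite{MN}.

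\section{Examples}

\subsection{The spin-one Heisenberg chain}

Let $h_x=\mathbf S_x\cdot\mathbf S_{x+1}$ with spin one. We rely here on two recent preprints. The computer-assisted result of \cite{OAI} states that on every even ring of length at least $60$ the ground state is unique, with a gap larger than $\frac4{105}\log\frac{80}{79}$. A weak$^*$ limit of these ground states is translation invariant and satisfies (G). Tasaki \cite{Ta} showed that the translation invariant ground state is unique. By Proposition \ref{prop:criteria}(i), condition (U) holds.

Given these two results, Theorem \ref{thm:main} and Corollary \ref{cor:bulk} apply. So the Haldane gap is stable under all perturbations that are small in the norm \eqref{eq:norm}. The perturbation may be disordered, may have infinite range, and may break every symmetry of the model.

\subsection{Optimality of the decay condition}\label{ex:decay}

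Let $v_I\ge0$ be numbers indexed by the intervals of $\Z$. Suppose first that $\sup_x\sum_{I\ni x}v_I<\infty$. Then Theorem \ref{thm:main} applies to $t\Phi$ for small $t$, whenever $\Phi$ is supported on intervals and $\norm{\Phi(I)}\le v_I$.

Suppose instead that the supremum is infinite. Take independent qubits with $H_\La=N_\La$, and put $\Phi(I)=v_I(1-Q_I)$. Then $H_\La+t\Phi_\La$ is diagonal in the product basis. Flipping the spin $x$ in the state $\Om$ changes the energy by
\[
1-t\sum_{I:\ x\in I\subset\La}v_I .
\]
For every $\ep>0$ we can choose $x$ and $\La$ so that this is negative at $t=\ep$. The ground state then changes, and the gap vanishes at some $t\in(0,\ep)$. So the bounds $\norm{\Phi(I)}\le v_I$ guarantee stability exactly when they give a finite norm \eqref{eq:norm}.

\end{document}
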